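# The Kodaira dimension of spaces of rational curves on general Fano hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^n$ be a general hypersurface of degree $d\le n$. For all but finitely many pairs $(n,d)$, and for every $e$, we determine the Kodaira dimension of every sweeping component of the space of rational curves of degree $e$ on $X$. It is rationally connected, birationally Calabi–Yau, or of general type according as $d(de+1)-(n+1)(e+1)$ is negative, zero, or positive. We also prove that the Kontsevich spaces of $X$ have canonical singularities for every $e$ when $n\ge 5d+13$.

## 1. Introduction

We work over $\mathbb C$. Let $X\subset \mathbb P^n$ be a smooth hypersurface of degree $2\le d\le n$ and index $\iota=n+1-d$. Let $R_e(X)$ be the closure in the Hilbert scheme of the locus of smooth rational curves of degree $e$. A component of $R_e(X)$ is *sweeping* if its curves cover $X$. "General" means lying in a dense open set that may depend on $e$, so a very general $X$ is general for all $e$.

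Motivated by Kollár's approach to non-unirationality, Starr [S] and Beheshti [B] asked for the Kodaira dimension of the sweeping components, and for which $(n,d,e)$ they are uniruled. The best previous results are as follows.

- For general $X$, the spaces $R_e(X)$ are rationally connected if $d^2\le n$ (de Jong–Starr [dJS], after Harris–Starr [HS]).
- The sweeping components are not uniruled if $(n+1)/2\le d\le n-3$. For general $X$ they are also not uniruled if, roughly, $d\ge e\sqrt n$ (Beheshti [B]; see also Beheshti–Riedl [BR]). Beheshti suggested that $d^2+d\ge 2n+2$ should suffice for all $e$.
- Starr [S] showed that the canonical class of the Kontsevich stack $\overline{\mathcal M}_{0,0}(X,e)$ is often big. He proved that the stack has canonical singularities when $X$ is general and $d+e\le n$, and reduced the corresponding statement for the coarse space to inversion of adjunction.
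- Glas and Hase-Liu [GH] proved that the open part $\mathcal M_{0,0}(X,e)$ has terminal singularities for every smooth $X$ and all $e$, provided $n$ is exponentially large in $d$.

As far as I know, no Fano hypersurface was known to have sweeping components of general type for infinitely many $e$. Put
$$\nu=d(de+1)-(n+1)(e+1)=(d^2-n-1)e-\iota .$$

**Theorem A.** *Assume $n\ge100$ or $n\ge5d+13$. Let $e\ge 1$, let $X$ be general, and let $R$ be a sweeping component of $R_e(X)$.*

1. *If $\nu<0$, then $R$ is rationally connected.*
2. *If $\nu=0$, then $R$ is birational to a projective variety with canonical singularities and $K\sim_{\mathbb Q}0$. In particular it has Kodaira dimension $0$.*
3. *If $\nu>0$, then $R$ is of general type.*

For $d\le n-2$ the space $R_e(X)$ is irreducible [RY], so $R=R_e(X)$. The theorem also covers $d=n-1$ and $d=n$, without assuming irreducibility.

**Corollary.** *Let $n\ge100$ and let $X$ be very general.*

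- *All the spaces $R_e(X)$ are rationally connected if and only if $d^2\le n+1$. Otherwise every sweeping component with $e>\iota$ is of general type.*
- *No sweeping component of any $R_e(X)$ is uniruled if and only if $d^2+d\ge2n+2$.*

One ingredient of Theorem A is of independent interest.

**Theorem B.** *If $n\ge5d+13$, $e\ge1$ and $X$ is general, then $\overline{\mathcal M}_{0,0}(X,e)$ and its coarse moduli space have canonical singularities.*

Theorem A omits finitely many pairs $(n,d)$. Some must be omitted: the space of conics on a cubic fourfold is uniruled, although $\nu=3$. The theorem does not exclude uniruled sweeping *subvarieties* of $R$, so it does not settle unirationality.

Sections 2 and 3 prove Theorem B by bounding the ranks of the quadratic obstructions, and deduce Theorem A for $n\ge5d+13$. Sections 4 and 5 treat larger $d$ without analysing singularities. There we use Riemann–Roch on the family of curves, as Beheshti did, and we bound the $R^1$ term that obstructed her argument.

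### Notation and cited results

Write $\mathbb P^n=\mathbb P(V)$ for the space of lines in $V$. Put $S_k=\operatorname{Sym}^kV^*$ and $X=\{F=0\}$, and let $A_k$ be the space of binary forms of degree $k$ in $s,t$. For a bundle on $\mathbb P^1$, $\mu_{\max}$ and $\mu_{\min}$ are the largest and smallest degrees of its line bundle summands. We use the following results.

- **(T1)** [E] If a morphism is flat at a point, and the base and the fibre have rational singularities there, then so does the total space. In particular, a point whose tangent cone has rational singularities is a rational singularity. Recall also that Gorenstein rational singularities are canonical.
- **(T2)** [Mu] A local complete intersection (lci) variety whose jet schemes are all irreducible has rational singularities.
- **(T3)** [K] If $D$ is a normal Cartier divisor on a normal variety $Y$ and $(D,\Delta|_D)$ is log canonical, then $(Y,D+\Delta)$ is log canonical near $D$. We use this for $Y$ lci and $\Delta$ effective and Cartier.
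- **(T4)** [HRS] If $d<(n+1)/2$ and $X$ is general, then $\overline{\mathcal M}_{0,0}(X,e)$ is an integral lci stack of dimension $\iota e+n-4$. Its general point is an embedded smooth curve.
- **(T5)** ([C], [V]; see [B, §5]) If $X$ is general, then $h^*T_X(1)$ is globally generated for every $h:\mathbb P^1\to X$ of degree at most $e$.
- **(T6)** [B, §5] Let $C$ be a fibre of a smooth surface fibred in rational curves. If a vector bundle $E$ is globally generated on each irreducible component of $C$, then $H^1(C,E|_C)=0$.
- **(T7)** ([CP]; see also [Sc]) A smooth projective variety $M$ is of general type if some tensor power of $\Omega_M$ contains a big line bundle.
- **(T8)** [Z] A projective variety with klt singularities and $-K$ ample is rationally connected.

## 2. A Hessian estimate

Let $e\geq1$, and let $f\in V\otimes A_e$ have no zero on $\mathbb P^1$ and satisfy $F(f)=0$. Let $p=\{s=0\}$. Near $f$, the scheme of maps $\mathbb P^1\to X$ that agree with $f$ at $p$ is the zero scheme of the $de$ equations
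$$\Phi:V\otimes A_{e-1}\to A_{de-1},\qquad \Phi(h)=F(f+sh)/s .$$
An *obstruction* is a nonzero $\alpha\in A_{de-1}^*$ with $\alpha\circ d\Phi_0=0$. The Hessian of $\alpha\circ\Phi$ at $0$ is
$$B(h,h')=\alpha\big(s\,\nabla^2F(f)(h,h')\big).$$

**Proposition 2.1.** *If $n\ge5d+13$ and $F$ is general, then $\operatorname{rk}B>2de+4$ for every $f$ and every obstruction $\alpha$.*

The proof differentiates with respect to $F$, in the spirit of Clemens and Voisin.

*Proof.* **Step 1.** *If $q\in A_e$ and $\alpha(qA_{(d-1)e-1})=0$, then $q=0$.*

Suppose $q\ne0$. Since $X$ is smooth, some linear combination $g$ of the forms $\partial_iF(f)$ is coprime to $q$. Then $qA_{(d-1)e-1}+gA_{e-1}=A_{de-1}$. But $\alpha$ kills both summands, a contradiction.

**Step 2: varying $F$.** Stratify the variety of triples $(F,f,\alpha)$ into finitely many smooth pieces on which $\operatorname{rk}B$ is constant. By generic smoothness, each piece is submersive over $S_d$ at all its points above a general $F$. So every $G\in S_d$ lifts to a tangent vector $(G,\dot f,\dot\alpha)$ of the piece containing our triple.

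The derivative of a family of symmetric forms of constant rank vanishes on the kernel. Hence, for $h,h'\in\ker B$,
$$\alpha\big(s\nabla^2G(f)(h,h')\big)+\alpha\big(s\nabla^3F(f)(h,h',\dot f)\big)+\dot\alpha\big(s\nabla^2F(f)(h,h')\big)=0.\tag{1}$$

**Step 3: kernel elements of low degree.** For $0\le j\le 2e-2$, the formula for $B$ pairs $V\otimes A_j$ with $V\otimes A_{2e-2-j}$. Let $r_j$ be the rank of this pairing and $J_j\subset V\otimes A_j$ its kernel. Then
$$sJ_j+tJ_j\subset J_{j+1},\qquad sJ_j\cap tJ_j=stJ_{j-1}.$$
So $\dim J_j$ is convex in $j$, and $r_j$ is concave. Since $r_j=r_{2e-2-j}$, we get $r_j\le r_{e-1}=\operatorname{rk}B$.

Choose linear forms $x_0,x_1$ such that $f_0=x_0(f)$ and $f_1=x_1(f)$ are coprime. Let $U\subset V$ be their common kernel, of dimension $n-1$. Write $e-1=2a+c$ with $c\in\{0,1\}$, and put
$$J=J_a\cap(U\otimes A_a),\qquad w=\frac{\dim J}{a+1}.$$
Then
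$$\operatorname{rk}B\ge r_a\ge(a+1)(n-1-w).\tag{2}$$
Let $\Pi\subset\operatorname{Sym}^2U\otimes A_{e-1}$ be the span of $J\cdot J\cdot A_c$. We bound $\dim\Pi$ in both directions.

**Step 4:** $\dim\Pi\ge ew^2/2$.

Fix a basis $u_i$ of $U$. Let $I_i\subset A_a$ be the space of $u_i$-coefficients of those elements of $J$ whose earlier coefficients vanish. The numbers $k_i=\dim I_i\le a+1$ sum to $\dim J$.

Nonzero spaces of binary forms satisfy $\dim(II')\ge\dim I+\dim I'-1$, as one sees from orders of vanishing at a point. Taking leading coefficients in the lexicographic order on the $u_iu_j$ therefore gives
$$\dim\Pi\ \ge\sum_{i\le j,\ k_ik_j\ne0}(k_i+k_j-1+c)\ \ge\ \sum_{i\le j}\frac{e\,k_ik_j}{(a+1)^2}\ \ge\ \frac{ew^2}{2}.$$
The middle inequality holds because $(k+k'-1+c)/(kk')$ is nonincreasing in $k,k'\ge1$.

**Step 5:** $\dim\Pi\le(2n+d+1)e$.

Impose on $b\in\Pi$ the conditions
$$\nabla^2F(f)(b)=0\ \text{ in }A_{(d-1)e-1},\qquad \alpha\big(s\nabla^3F(f)(b,h)\big)=0\ \text{ for all }h\in V\otimes A_{2e-1}.$$
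These are at most $(d-1)e+2(n+1)e$ linear conditions. It suffices to show that they force $b=0$.

Every element of $bA_{e-1}$ is a sum of products of two elements of $JA_{e-1-a}\subset\ker B$. So (1) applies to it, and the last two terms of (1) vanish by our conditions.

Take $G=Q\cdot g(x_0,x_1)$, with $Q\in S_2$ and $g$ of degree $d-2$. On $\operatorname{Sym}^2U$ we have $\nabla^2G=g\,\nabla^2Q$. Thus $\alpha$ kills
$$s\,\nabla^2Q(b)\cdot A_{e-1}\cdot\mathbb C[f_0,f_1]_{d-2}=s\,\nabla^2Q(b)\cdot A_{(d-1)e-1},$$
where the equality holds because $f_0,f_1$ are coprime. By Step 1, $\nabla^2Q(b)=0$ for all $Q$. Hence $b=0$.

**Conclusion.** Put $z=n-4d-5\ge d+8$. Steps 4 and 5 give
$$w^2\le4n+2d+2=4z+18d+22\le22z-122<z^2.$$
So $n-1-w>4d+4$. Since $a+1\ge\max(1,e/2)$, the proposition follows from (2). ∎

## 3. The range $n\ge5d+13$

The next lemma counts jets by exponential sums, as in [GH]. Here only quadratic sums are needed.

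**Lemma 3.1.** *Let $\Psi_1,\dots,\Psi_c$ be functions on a smooth variety that vanish at a point $o$. Suppose that every nontrivial linear combination with zero differential at $o$ has Hessian of rank greater than $2c$. Then $\{\Psi=0\}$ has codimension $c$ and a rational singularity at $o$.*

*Proof.* We may assume that the first $c-k$ functions have independent differentials and the last $k$ have zero differential. Restrict to the smooth zero locus of the first $c-k$, say of dimension $N$. This lowers Hessian ranks by at most $2(c-k)$. So the last $k$ functions have quadratic parts $Q_1,\dots,Q_k$, all of whose nontrivial combinations have rank at least $2k+1$.

By (T1), it suffices to show that $Y=\{Q_1=\dots=Q_k=0\}\subset\mathbb A^N$ has codimension $k$ and rational singularities.

Spread out and reduce to a finite field $\mathbb F_q$ of odd characteristic, preserving the rank condition over $\overline{\mathbb F}_q$. Let $O=\mathbb F_q[z]/z^m$. By orthogonality of characters, $\#Y(O)/q^{m(N-k)}$ is the sum, over $\beta\in O^k$, of the normalized Gauss sums of $\sum\beta_iQ_i$.

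The term $\beta=0$ is $1$. For $1\le j\le m$, at most $q^{jk}$ vectors $\beta$ are exactly divisible by $z^{m-j}$. Each gives a Gauss sum modulo $z^j$ of a form whose reduction has rank at least $2k+1$. Its absolute value is therefore at most $q^{-j(2k+1)/2}$. Hence
$$\#Y(O)=q^{m(N-k)}\big(1+O(q^{-1/2})\big).$$

Every component of the corresponding jet scheme has dimension at least $m(N-k)$. By the Lang–Weil estimates, this jet scheme is geometrically irreducible of that dimension, and the same follows in characteristic $0$. The cases $m=1,2$ show that $Y$ is an irreducible, generically smooth complete intersection, hence a variety. Now apply (T2). ∎

### Proof of Theorem B

**The stack.** By Proposition 2.1 and Lemma 3.1, the fibres of the evaluation map
$$\operatorname{ev}_p:\operatorname{Mor}_{e'}(\mathbb P^1,X)\to X\qquad(0\le e'\le e)$$
have the expected dimension and rational singularities. The source is cut out by $de'$ equations in a scheme smooth over $X$, so $\operatorname{ev}_p$ is flat.

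Let $f:C\to X$ be a stable map. Build $C$ by attaching one component at a time. This exhibits $\operatorname{Mor}(C,X)$, near $f$, as a tower of base changes of the maps $\operatorname{ev}_p$. By (T1) it has rational singularities, and its dimension is $\iota e+n-1$.

Now consider the scheme of maps to $X$ from the fibres of a versal deformation of $C$. It is cut out by $de+1$ equations in the corresponding smooth scheme of maps to $\mathbb P^n$. By the dimension count it is flat over the deformation space, so it has rational singularities by (T1). It is also a smooth chart of $\overline{\mathcal M}=\overline{\mathcal M}_{0,0}(X,e)$. Thus $\overline{\mathcal M}$ is lci and canonical, and it is flat over the stack of nodal curves.

**The coarse space.** Étale locally, the coarse space $\overline M$ is $Y/G$. Here $Y\to\overline{\mathcal M}$ is étale and $G$ is a finite group, which acts faithfully by (T4). Let $v$ be a divisorial valuation over $Y$, with inertia group $\langle g\rangle$ of order $r$. We claim that its log discrepancy satisfies
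$$\operatorname{ld}_Y(v)\ge r.\tag{3}$$
Applied to prime divisors on $Y$, this shows that $Y\to Y/G$ is étale in codimension one. The log discrepancies of $Y/G$ are then the numbers $\operatorname{ld}_Y(v)/r\ge1$, which proves the theorem.

To prove (3) we may assume $r>1$. Henselize $Y$ at a closed point $[f:C\to X]$ of the centre of $v$. Then $g$ is a nontrivial automorphism of $f$. We shall construct functions $\phi,\psi$ on $Y$ such that

- $g$ acts on $\phi$ and $\psi$ by mutually inverse nontrivial characters;
- $\{\phi=\psi=0\}$ has codimension $2$ and rational singularities.

The group $\langle g\rangle$ acts trivially on the residue field of $v$ and faithfully on $\mathfrak m_v/\mathfrak m_v^2$. So the first property makes $v(\phi\psi)$ a positive multiple of $r$. By the second property, (T1) and two applications of (T3), the pair $(Y,\{\phi\psi=0\})$ is log canonical. Hence $\operatorname{ld}_Y(v)\ge v(\phi\psi)\ge r$.

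*Construction of $\phi$ and $\psi$.* By stability, $g$ is not the identity on some noncontracted component $C_1$. Let $C'$ be the smallest connected subcurve containing all translates of $C_1$. Then $C_1$ meets the rest of $C'$ in a single point $p$, unless $C'=C_1$, in which case we choose any $p\in C_1$.

Let $p_0\in C_1$ be general, with orbit $p_j=g^jp_0$ for $j\in\mathbb Z/l$. Here $l\ge2$. The stabilizer of $C_1$ acts on it through a cyclic group, of order $k$ say. So $f|_{C_1}$ factors through a map $\bar f$ from the quotient curve.

Let $W\subset T_{X,f(p_0)}$ be the fibre of the ample part of $\bar f^*T_X$. The summands of $\bar f^*T_X$ have degree at most $2\deg\bar f$, because $\Omega_X(2)$ is globally generated. Hence $\dim W\ge\iota/2\ge3$. The ample summands pull back to line bundles of degree at least $k$. So sections of $f^*T_X|_{C_1}(-p)$ can take arbitrary values in $W$ at the $k$ points $p_j\in C_1$.

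Choose local functions $u_0,u_1,u_2$ on $X$, vanishing at $f(p_0)$, with these properties:

- $u_0\circ f$ is a local parameter at $p_0$;
- $du_1$ and $du_2$ kill the tangent line of the curve and are independent on $W$.

The equation $u_0=0$ extends each $p_j$ to a section of the universal curve over $Y$, and $g$ permutes these sections cyclically. With $\zeta$ a primitive $l$-th root of unity, put
$$\phi=\sum_j\zeta^ju_1(f(p_j)),\qquad\psi=\sum_j\zeta^{-j}u_2(f(p_j)).$$
The first property is clear.

For the second, build $C$ in the following order: the components of $C'$ other than $C_1$ (or just the point $p$ if there are none), then $C_1$, then the rest. On $\operatorname{Mor}(C,X)$, the functions $\phi,\psi$ are pulled back from $\operatorname{Mor}(C',X)$. At the step that attaches $C_1$, the fibre is a scheme $\{\Phi=0\}$ as in Section 2. Its tangent space is $H^0(f^*T_X|_{C_1}(-p))$, on which $d\phi,d\psi$ are independent by construction.

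So any combination of $\Phi,\phi,\psi$ with zero differential involves $\Phi$ only. By Proposition 2.1 its Hessian has rank greater than $2(d\deg f|_{C_1}+2)$. By Lemma 3.1, imposing $\phi=\psi=0$ on this fibre gives a rational singularity of codimension $2$. The tower argument above now gives the second property. ∎

### Proof of Theorem A for $n\ge5d+13$

By (T4), $R$ is birational to $\overline M$. Let $\mathcal H$ be the divisor of curves meeting a fixed linear space of codimension $2$. It is big, being the pullback of an ample class on the Chow variety. Let $\Delta_i$ be the boundary divisor of type $(i,e-i)$.

Since $\overline{\mathcal M}\to\overline M$ is an isomorphism in codimension one, the canonical class formula ([Pan], [S, §10]) reads
$$K_{\overline M}\sim_{\mathbb Q}\frac{\nu}{2e}\,\mathcal H+\sum_{1\le i\le e/2}\Big(\frac{\iota\, i(e-i)}{2e}-2\Big)\Delta_i .\tag{4}$$
The boundary coefficients are at least $\iota/4-2>0$. If $\nu>0$, then $K_{\overline M}$ is big, and Theorem B shows that $\overline M$ is of general type.

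Suppose $\nu\le0$. We claim that the natural rational map $\overline M\dashrightarrow\mathbb P(V\otimes A_e)/\!/SL_2$ is a morphism (compare [Par]). Every stable map has a component $C_0$ such that the trees attached to it have degrees $e_j\le e/2$. Along any one-parameter smoothing, the limit is the semistable point $f|_{C_0}\cdot\prod l_j^{e_j}$, where $l_j$ vanishes at the $j$-th attaching point. If $C_0$ is not unique, a node $z$ splits the degree evenly, and both choices give the class of $(st)^{e/2}f(z)$. So the limit depends only on $f$. As $\overline M$ is normal, the claim follows.

Let $\beta:\overline M\to M'$ be the induced birational morphism to the normalization of the image. A general point of a boundary divisor has two components, of degrees $i\le e-i$. Its image depends only on the pointed component of degree $e-i$. That component varies in dimension $\iota(e-i)+n-3<\dim\overline M-1$. So $\beta$ contracts every boundary divisor.

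The resultant of two coordinates of $f$ is an invariant of degree $2e$, and it cuts out $\mathcal H$ away from the boundary. Hence $\beta^*\mathcal A\sim_{\mathbb Q}\mathcal H+E$, with $\mathcal A$ ample and $E\ge0$ supported on the boundary. Since $\nu\le 0$, (4) becomes
$$K_{\overline M}\sim_{\mathbb Q}\frac{\nu}{2e}\beta^*\mathcal A+E',$$
with $E'$ effective and $\beta$-exceptional. Therefore $K_{M'}\sim_{\mathbb Q}\frac\nu{2e}\mathcal A$, and $M'$ is canonical because $\overline M$ is. This proves case 2, and case 1 follows from (T8). ∎

## 4. Splitting types on a general curve

Let $X$ be general, and let $f:\mathbb P^1\to X$ parametrize a general curve $C$ of a sweeping component. Put $L=f^*\mathcal O(1)$ and
$$\mathcal Q=f^*T_{\mathbb P^n}(-1)=(V\otimes\mathcal O)/L^{-1}=\bigoplus_{i=1}^n\mathcal O(a_i),\qquad a_1\ge\dots\ge a_n\ge0,\quad\sum a_i=e .$$
Let $\mathcal K_k=\ker(S_k\otimes\mathcal O\to L^k)$, so that $\mathcal K_1=\mathcal Q^*$. Let $\mathcal K_d'\subset\mathcal K_d$ be the subbundle of forms that are singular at the given point. For a bundle $\mathcal B$ on $\mathbb P^1$, let $\mathcal N(\mathcal B)$ be the quotient of $\mathcal End\,\mathcal B$ formed by its summands of degree at most $-2$.

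**Lemma 4.1.** *There are surjections $\mathcal K_d\to\mathcal N(\mathcal Q)$ and $\mathcal K'_d\to\mathcal N(f^*T_X)$.*

*Proof.* Let $\mathcal X\subset S_d\times\mathbb P^n$ be the universal smooth hypersurface. Let $\mathcal B$ be $T_{\mathbb P^n}|_{\mathcal X}$ in the first case and $T_{\mathcal X/S_d}$ in the second. Put $\mathcal N=\mathcal N(f^*\mathcal B)$. Pull back the Atiyah sequence of $\mathcal B$:
$$0\to\mathcal End\,f^*\mathcal B\to f^*\mathrm{At}(\mathcal B)\to f^*T_{\mathcal X}\to0 .$$

The bundle $f^*T_{\mathcal X}$ is globally generated, so $\operatorname{Mor}(\mathbb P^1,\mathcal X)$ is smooth at $f$. Since $(F,f)$ is general, the splitting type of $f^*\mathcal B$ is constant nearby. The connecting map $H^0(f^*T_{\mathcal X})\to H^1(\mathcal End\,f^*\mathcal B)$ is the Kodaira–Spencer map of this family of bundles, so it vanishes.

For $b\ge0$ and $c\ge2$, the map
$$\operatorname{Ext}^1(\mathcal O(b),\mathcal O(-c))\to\operatorname{Hom}\big(H^0(\mathcal O(b)),H^1(\mathcal O(-c))\big)$$
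is injective, being dual to multiplication $A_b\otimes A_{c-2}\to A_{b+c-2}$. So the pushout of the sequence to $\mathcal N$ splits. We obtain a surjection $\rho:f^*\mathrm{At}(\mathcal B)\to\mathcal N$.

The bundle $\mathcal B$ is pulled back along a smooth $GL(V)$-equivariant map $\mathcal X\to Z$. In the first case $Z=\mathbb P^n$. In the second, $Z$ is the complement of the zero section in $\Omega_{\mathbb P^n}(d)$, and the map is $(F,x)\mapsto dF_x$. The vertical tangent bundle lifts to $\mathrm{At}(\mathcal B)$, and its pullback $\mathcal K$ under $f$ is $\mathcal K_d$ or $\mathcal K'_d$ respectively.

In both cases $GL(V)$ acts transitively on the frame bundle of $\mathcal B$ over $Z$. Hence $(\mathfrak{gl}(V)\otimes\mathcal O)\oplus\mathcal K\to f^*\mathrm{At}(\mathcal B)$ is surjective. As $\mathcal N$ is negative, $\rho$ kills the first summand. So $\mathcal K\to\mathcal N$ is surjective. ∎

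The scroll in the next proof is in the spirit of Clemens–Ran [CR].

**Proposition 4.2.** *If $n\ge100$, then $a_1\le\max(1,e/10)$.*

*Proof.* Suppose not. Put $b=a_{n-11}\le e/89$ and $\tau=a_1-b$. Then $\tau>e/12$. Also $\tau\ge2$, since either $b=0$ or $e\ge89$.

Let $\mathcal P$ be the sum of the summands of degree at least $\tau$ in
$$\mathcal K_d^*=(\operatorname{Sym}^dV\otimes\mathcal O)/L^{-d}.$$
By Lemma 4.1, $\mathcal P$ contains $\bigoplus_{i\ge n-11}\mathcal O(a_1-a_i)$. So $\mathcal P$ has rank at least $12$, and
$$\deg\mathcal P\ge12\tau>e.\tag{5}$$

Let $\mathcal F\subset\mathcal Q$ be the sum of the summands of degree at least $\tau$. Its rank $j$ satisfies $1\le j\le11$. Let $\mathcal E\subset V\otimes\mathcal O$ be the preimage of $\mathcal F$. Let $\mathcal E_0\subset\mathcal E$ be the sum of the summands of degree at least $-b$.

Dualizing the surjection $S_{d-1}\otimes\mathcal K_1\to\mathcal K_d$ embeds $\mathcal K_d^*$ in $\operatorname{Sym}^{d-1}V\otimes\mathcal Q$. By degrees, $\mathcal P$ lands in $\operatorname{Sym}^{d-1}V\otimes\mathcal F$. A symmetric tensor in $\operatorname{Sym}^{d-1}V\otimes\mathcal E$ lies in $\operatorname{Sym}^d\mathcal E$, so $\mathcal P\subset\operatorname{Sym}^{d-1}\mathcal E\otimes\mathcal F$. The summands of $\mathcal E$ have degree at most $0$, and those of $\mathcal F$ have degree at most $a_1$. Comparing degrees again,
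$$\mathcal P\subset\operatorname{Sym}^{d-1}\mathcal E_0\otimes\mathcal F.\tag{6}$$

**Case 1: $L^{-1}\not\subset\mathcal E_0$.** At a general point, write $V=\mathbb Cf\oplus V'$ with $\mathcal E_0\subset V'$. Represent an element of $\mathcal P$ as $\sum_{k\ge1}f^{d-k}T_k$, with $T_k\in\operatorname{Sym}^kV'$. By (6), its contractions with elements of $V'^*$ lie in $\operatorname{Sym}^{d-1}\mathcal E_0$. This forces $T_k=0$ for $k<d$ and $T_d\in\operatorname{Sym}^d\mathcal E_0$. Hence $\mathcal P$ lies in the saturation of the subsheaf $\operatorname{Sym}^d\mathcal E_0\subset\mathcal K_d^*$.

The colength $z$ of this subsheaf in its saturation is the number of zeros of $L^{-d}\to\operatorname{Sym}^dV/\operatorname{Sym}^d\mathcal E_0$. Expanding $f^d$ locally shows that these are the zeros of $L^{-1}\to\mathcal E/\mathcal E_0$, with the same multiplicities. As $\mathcal E/\mathcal E_0$ is negative, $z<e$. Subsheaves of $\operatorname{Sym}^d\mathcal E_0$ have degree at most $0$, so $\deg\mathcal P\le z<e$. This contradicts (5).

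**Case 2: $L^{-1}\subset\mathcal E_0$.** The negative bundle $\mathcal E/\mathcal E_0$ is then a quotient of $\mathcal F$, so it is zero. Therefore
$$(n-22)b\le\deg(\mathcal Q/\mathcal F)=-\deg\mathcal E\le12b.$$
So $b=0$, and $\mathcal Q=\mathcal O(a)^j\oplus\mathcal O^{n-j}$ with $a=a_1\ge2$.

Let $c_k=h^1(\mathcal K_k\otimes\mathcal O(a-2))$. This is the codimension of $f^*S_k\cdot A_{a-2}$ in $A_{ke+a-2}$. We have $c_0=0$ and $c_1=j$, and Lemma 4.1 gives $c_d\ge j(n-j)$.

We bound $c_d$ from above by Castelnuovo's method. A general hyperplane cuts $C$ in a set $\Gamma$ of $e$ distinct points. Trivialize $L|_\Gamma$ by another linear form. Let $W_k\subset\mathbb C^\Gamma$ be the restriction of $f^*S_k\cdot A_{a-2}$. Then
$$c_k\le c_{k-1}+\operatorname{codim}W_k,\qquad \operatorname{codim}W_1\le j,\qquad W_k\subset W_{k+1}.$$
If $W_k=W_{k+1}$, then $W_k$ is stable under multiplication by the affine coordinates, which separate the points of $\Gamma$. It is then an ideal containing a unit, so it equals $\mathbb C^\Gamma$. Thus the codimension drops at each step until it reaches $0$. This gives $c_d\le j(j+1)/2<j(n-j)$, a contradiction. ∎

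**Corollary 4.3.** *If $n\ge100$ and $\iota e\ge7$, then $\mu_{\max}(N_{C/X})\le\frac12\deg N_{C/X}$.*

*Proof.* The bundle $\mathcal K'_d$ is a quotient of $S_{d-2}\otimes\mathcal K_1^{\otimes2}$. So Lemma 4.1 gives $\mu_{\max}(f^*T_X)\le\mu_{\min}(f^*T_X)+2a_1$. A line subbundle of $N_{C/X}$ of degree $c$ lifts to a rank two subbundle of $f^*T_X$ of degree $c+2$. Hence
$$\mu_{\max}(N_{C/X})\le4a_1+\frac{2\iota e}{n-1}-2 .$$
This is at most $\iota e/2-1$ if $a_1\le e/10$, and also if $a_1=1$ and $\iota e\ge7$. ∎

## 5. The range $n\le5d+12$

**Theorem 5.1.** *Let $n\ge100$ and $e\ge2$, and suppose $d^2-n-1>\frac32\iota+15$. If $X$ is general, then every sweeping component $R$ of $R_e(X)$ is of general type.*

This completes the proof of Theorem A. Indeed, if $100\le n\le5d+12$, then $d\ge18$, and
$$d^2-n-1-\tfrac32\iota\ \ge\ d^2-11d-\tfrac{65}2\ >\ 15 .$$
In particular $\nu>0$ for all $e$. Theorem 5.1 covers $e\ge2$. For $e=1$, the variety of lines is smooth with canonical bundle $\mathcal O(\nu/2)$, which is ample.

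To prove Theorem 5.1, let $M\to R$ be a projective resolution. **Assume that $M$ is not of general type.**

### 5.1. A degree function

Consider the line bundles on $M$ that receive a nonzero map from $T_M^{\otimes m}$ for some $m\ge0$. They are closed under tensor product. By (T7), the convex cone they span in $N^1(M)_{\mathbb R}$ misses the open cone of negatives of big classes.

So there is a linear form $\deg$ on $N^1(M)_{\mathbb R}$ that is nonnegative on all these line bundles and positive on big classes. We apply it to sheaves through $c_1$. Effective divisors, torsion sheaves and $T_M$ all have nonnegative degree.

Since only divisor classes matter, we work over an open set $M^\circ$ whose complement has codimension at least $2$. We shrink it freely subject to this condition.

Let $\pi:\mathcal C\to M^\circ$ be any flat projective morphism with $\mathcal C$ smooth and general fibre $\mathbb P^1$. Let $\omega$ be its relative canonical class. We may assume that every fibre is a fibre of a smooth fibred surface, so that $R\pi_*\mathcal O=\mathcal O$. We regard a codimension two class $\xi$ on $\mathcal C$ as the real number $\deg\pi_*\xi$. Grothendieck–Riemann–Roch then reads
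$$\deg R\pi_*\mathcal G=\operatorname{ch}_2(\mathcal G)-\tfrac12c_1(\mathcal G)\cdot\omega.\tag{7}$$

Call a sheaf on $\mathcal C$ *generated* if, outside codimension two, it is a quotient of $\pi^*\mathcal T$ for some direct sum $\mathcal T$ of tensor powers $T_M^{\otimes m}$ with $m\ge0$. The determinant of a torsion-free quotient of a generated sheaf is generated.

**Lemma 5.2.**

(a) *If a divisor $\xi$ has degree $0$ on the general fibre, then $\xi^2\le0$.*

(b) *If $\eta,\eta'$ are generated line bundles, then $\eta\cdot\eta'\ge0$.*

(c) *Let $\mathcal G$ be torsion-free and generated. Suppose that on the general fibre it has degree $g>0$ and $\mu_{\max}\le\lambda g$. Then $2\operatorname{ch}_2(\mathcal G)\le\lambda\, c_1(\mathcal G)^2$.*

*Proof.* (a) The divisor $\xi$ is equivalent to a vertical one. So $-\pi_*\xi^2$ is effective, by Zariski's lemma.

(b) Let $\mathcal T,\mathcal T'$ generate $\eta,\eta'$, and let $g,g'\ge0$ be the fibre degrees of $\eta,\eta'$. Put $P=\mathbb P(\mathcal T)\times_{M^\circ}\mathbb P(\mathcal T')$. On $\mathcal C\times_{M^\circ}P$, the tautological sections of $\eta\otimes\mathcal O(1,0)$ and $\eta'\otimes\mathcal O(0,1)$ vanish simultaneously in codimension two. The pushforward of their zero scheme to $P$ is an effective divisor in the class $\pi_*(\eta\eta')+\mathcal O(g',g)$.

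This divisor gives a nonzero section of
$$\operatorname{Sym}^{g'}\mathcal T^*\otimes\operatorname{Sym}^g\mathcal T'^*\otimes\mathcal O(\pi_*(\eta\eta')),$$
which extends over $M$. So $\mathcal O(\pi_*(\eta\eta'))$ receives a nonzero map from a tensor power of $T_M$.

(c) First let $\mathcal G'$ be torsion-free of rank $r$, and isomorphic to $\mathcal O(b)^r$ on the general fibre. We claim
$$2r\operatorname{ch}_2(\mathcal G')\le c_1(\mathcal G')^2.\tag{8}$$
This is a case of Moriwaki's relative Bogomolov inequality [Mo], with a short proof in genus zero. Passing to the double dual can only increase $\operatorname{ch}_2$, so after shrinking $M^\circ$ we may take $\mathcal G'$ locally free. Then $R^1\pi_*\mathcal End\,\mathcal G'$ is torsion, and the trace form embeds $\pi_*\mathcal End\,\mathcal G'$ in its dual. So $\deg R\pi_*\mathcal End\,\mathcal G'\le0$, which is (8) by (7).

Now extend the Harder–Narasimhan filtration of $\mathcal G$ on the generic fibre to a saturated filtration. Let its graded pieces have ranks $r_i$, slopes $b_1>\dots>b_k\ge0$ and first Chern classes $\xi_i$. The classes $\eta_i=\xi_i+\dots+\xi_k$ are generated. Put $\eta_{k+1}=0$.

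Let $g_i$ be the fibre degree of $\eta_i$. Put $h_i=\eta_i^2/g_i$ if $g_i>0$, and $h_i=0$ otherwise. By (a) and (b), $h_i\ge0$ and $\eta_i^2=g_ih_i$ in all cases. Moreover
$$2\eta_i\cdot\eta_{i+1}\ge g_{i+1}h_i+g_ih_{i+1}.$$
If $g_{i+1}>0$, this is (a) applied to $g_{i+1}\eta_i-g_i\eta_{i+1}$. Otherwise it is (b). It follows that
$$\xi_i^2\le(g_i-g_{i+1})(h_i-h_{i+1})=r_ib_i(h_i-h_{i+1}).$$
By (8) and summation by parts,
$$2\operatorname{ch}_2(\mathcal G)\le\sum b_i(h_i-h_{i+1})\le b_1h_1\le\lambda\,c_1(\mathcal G)^2.\qquad∎$$

### 5.2. The family of curves

Pull the universal curve back to $M$ and normalize it. Over the generic point of each prime divisor of $M$, take the minimal resolution. This gives $\pi:\mathcal C\to M^\circ$ as above, together with $f:\mathcal C\to X$. No $(-1)$-curve in a fibre is contracted by $f$. Put $H=f^*\mathcal O(1)$ and
$$x=H^2,\qquad y=H\cdot\omega,\qquad\delta=-\omega^2,\qquad\sigma=x+ey .$$
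The class $\pi_*H^2$ is the incidence divisor $\mathcal H$, which is big. So $x>0$.

Let $P\subset M$ be a prime divisor over which the general fibre is singular. In that fibre, repeatedly contract a $(-1)$-curve of least degree with respect to the pushforward of $H$, until the fibre is smooth. Let $m_1\le m_2\le\cdots$ be the degrees of the contracted curves.

These satisfy $1\le m_j\le e/2$. The lower bound holds by minimality. The upper bound holds because, by adjunction, the $(-1)$-curves of a singular fibre have total multiplicity at least $2$. For a function $\varphi$, write
$$\langle\varphi(m)\rangle=\sum_P\sum_j\varphi(m_j)\deg P .$$
Then
$$\delta=\langle1\rangle,\qquad\sigma=\langle m(e-m)\rangle,\qquad\operatorname{ch}_2(T_{\mathcal C}-\pi^*T_M)=-\tfrac32\delta.\tag{9}$$

These come from identities in $N^1(M)$, which can be checked on general complete intersection curves in $M^\circ$. Over such a curve, $\mathcal C$ is a $\mathbb P^1$-bundle blown up $k$ times, once for each $m_j$. On that surface
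$$\omega^2=-k,\qquad (2H+e\omega)^2=-\sum(e-2m_j)^2,\qquad \tfrac12(c_1^2-2c_2)=-\tfrac32k,$$
and (9) follows.

**Lemma 5.3.** *We have $5\delta-\sigma/e\le15x$. If $a_1=1$, then moreover $y\le x$ and $\delta\le3x$.*

*Proof.* Suppose $a_1=1$. Then $V^*\otimes\mathcal O\to\pi_*\mathcal O(H)$ is generically surjective, and $R^1\pi_*\mathcal O(H)=0$. By (7), $x-y\ge0$. So $(e-1)\delta\le\sigma\le(e+1)x$, and all the claims follow.

Otherwise $2\le a_1\le e/10$ by Proposition 4.2, so $e\ge20$. If $10\le m\le e/2$, then $m(e-m)/e\ge5$. Hence
$$5\delta-\sigma/e\le5\langle1\rangle',$$
where $\langle\ \rangle'$ denotes the part of the sum with $m_j\le9$.

Two $(-1)$-curves that meet make up a whole fibre, so those of degree at most $9$ are disjoint. The contractions with $m_j\le9$ can therefore be performed over each local ring $\mathcal O_{M,P}$, by contracting all $(-1)$-curves of least degree simultaneously at each stage. They give a morphism $\varepsilon:\mathcal C\to\mathcal C_1$ to another fibration as in §5.1.

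Put $H_1=\varepsilon_*H$, so that $H_1^2=x+\langle m^2\rangle'$. The image of $V^*\otimes\mathcal O\to\mathcal O(H_1)$ is $\mathfrak b\cdot\mathcal O(H_1)$, for an ideal $\mathfrak b$ of codimension two.

On a transversal surface, $\mathfrak b\subset\varepsilon_*\mathcal O(-\sum m_jE_j)$, where the $E_j$ are the total exceptional divisors. The line bundle $\mathcal O(-\sum m_jE_j)$ is relatively globally generated, so its $R^1\varepsilon_*$ vanishes. By Riemann–Roch, its direct image has colength $\sum m_j(m_j+1)/2$.

Let $\mathcal G$ be the dual of the kernel of $V^*\otimes\mathcal O\to\mathcal O(H_1)$. It is generated, has $c_1=H_1$, and restricts to $\mathcal Q$ on the general fibre. The colength bound and Lemma 5.2(c) give
$$-H_1^2+\langle m^2+m\rangle'\ \le\ 2\operatorname{ch}_2(\mathcal G)\ \le\ \tfrac1{10}H_1^2 .$$
Rearranging, $\langle m(10-m)\rangle'\le11x$. Hence $\langle1\rangle'\le\frac{11}9x$, which suffices. ∎

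### 5.3. Proof of Theorem 5.1

Let $N=\operatorname{coker}(T_{\mathcal C}\to\pi^*T_M\oplus f^*T_X)$. It restricts to $N_{C/X}$ on a general fibre. We have $c_1(N)=\iota H+\omega$ and $\operatorname{ch}_2(f^*T_X)=\frac12(n+1-d^2)x$. So (7) and (9) give
$$2\deg R\pi_*N=-(d^2-n-1)x-\iota y+4\delta.\tag{10}$$

Let $N'\subset N$ be the image of $\pi^*T_M$. Put $N''=N'/\text{torsion}$ and $Q=N/N'$.

At a general point of $M$ we have $T_M=H^0(N_{C/X})$, and $N_{C/X}$ is globally generated. So $N$, $N'$ and $N''$ agree on the general fibre. Hence $c_1(Q)=D_0$ and $c_1(N'')=\iota H+\omega-D$, for vertical divisors $0\le D_0\le D$.

The sheaves $N'$ and $N''$ are quotients of $\pi^*T_M$, so their $R^1\pi_*$ vanish. Also $T_M$ maps to each of their direct images by a generic isomorphism. Therefore
$$\deg R\pi_*N'\ge0,\qquad\deg R\pi_*N''\ge0.\tag{11}$$

**Bounding the obstructions.** The sheaf $Q$ is a quotient of $f^*T_X$. By (T5) and (T6), $R^1\pi_*Q(H)=0$. As $\pi_*Q(H)$ is torsion,
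$$\deg R\pi_*Q=\deg R\pi_*Q(H)-H\cdot D_0\ge-H\cdot D .$$
Combining this with (10) and (11),
$$(d^2-n-1)x+\iota y-4\delta\le2H\cdot D.\tag{12}$$
It remains to bound $H\cdot D$. Put $\Lambda=\iota H+\omega-D=c_1(N'')$.

**Case $\iota e\ge7$.** By Corollary 4.3, Lemma 5.2(c) applies to $N''$ with $\lambda=\frac12$. Using (11), (7) and Lemma 5.2(a),
$$0\le4\deg R\pi_*N''\le\Lambda\cdot(\Lambda-2\omega)=(\iota H-D)^2+\delta\le\iota^2x-2\iota\,H\cdot D+\delta .$$
So $2H\cdot D\le\iota x+\delta$. Substitute this and $y=(\sigma-x)/e$ into (12), and apply Lemma 5.3:
$$\Big(d^2-n-1-\iota-\frac\iota e\Big)x\ \le\ 5\delta-\frac{\iota\sigma}e\ \le\ 15x .$$
Since $x>0$ and $e\ge2$, this contradicts the hypothesis.

**Case $\iota e\le6$.** Here $\iota\le3$, and $a_1=1$ by Proposition 4.2. Lemma 5.3 and $\sigma\ge0$ give $|y|\le x$ and $\delta\le3x$. By Lemma 5.2(b), $\Lambda\cdot H\ge0$, so $H\cdot D\le\iota x+y\le4x$. Now (12) gives $d^2-n-1\le23$. This is impossible, because $d\ge n-2$ and $n\ge100$.

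Both cases are contradictory, so $M$ is of general type. This proves Theorem 5.1, and with it Theorem A. ∎

The Corollary follows by reading off the sign of $\nu=(d^2-n-1)e-\iota$.
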